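\documentclass[a4paper,11pt]{article}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newcommand{\ri}{\mathrm{i}}
\newcommand{\re}{\mathrm{e}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\BZ}{\mathbb{Z}}
\newcommand{\BR}{\mathbb{R}}
\newcommand{\BC}{\mathbb{C}}
\newcommand{\bs}{\boldsymbol}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\Finst}{F^{\mathrm{inst}}_{\mathrm{NS}}}
\newcommand{\FNS}{F_{\mathrm{NS}}}
\newcommand{\tNS}{t_{\mathrm{NS}}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\Wr}{Wr}
\DeclareMathOperator{\Tr}{Tr}
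\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator*{\Res}{Res}
\DeclareMathOperator{\dist}{dist}

\title{Fredholm Determinants, Instanton Sums and the Hierarchy of Quantization Conditions for Deformed Schr\"odinger Operators}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the differential equation of order $N$ whose Fourier transform is the eigenvalue equation of $2\Lambda^N\cosh p+V_N(y)$. Baerman, Grassi and Ravazzini showed that its spectrum is the zero set of a Weyl-orbit sum of monodromy data. We prove that this sum is the Fredholm determinant, up to a factor independent of the potential and the energy. We then prove that the monodromy data are given by the Nekrasov--Shatashvili limit of the sum over Young diagrams. This establishes the conjecture of Grassi and Mari\~no in its gauge-theoretic form, together with its determinant version. We also find the quantization conditions for the whole hierarchy of problems between this one and the quantum Toda chain, at all values of the parameters. They classify the points where tunneling is suppressed, which are the Toda points for $N=3,4$ but form a larger set for $N\ge5$.
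\end{abstract}

\section{Introduction}

The subject of this paper is the differential equation of order $N\ge 2$
\begin{equation}\label{eq:ode}
\left(t(P)+2\Lambda^N\cosh x\right)\phi(x)=0\,,\qquad P=-\ri\partial_x\,,\qquad t(y)=y^N+\sum_{k=2}^N(-1)^ku_k\,y^{N-k}\,,
\end{equation}
where $\Lambda>0$ and $u=(u_2,\dots,u_N)\in\BC^{N-1}$. We set $\hbar=1$; it is restored by $\Lambda\to\Lambda/\hbar$ and $u_k\to u_k/\hbar^k$. Write $t=V_N-E$ with $E=(-1)^{N+1}u_N$. The Fourier transform of \eqref{eq:ode} is then the deformed Schr\"odinger equation
\begin{equation}\label{eq:diff}
\Lambda^N\left(\psi(y+\ri)+\psi(y-\ri)\right)+V_N(y)\psi(y)=E\psi(y)\,.
\end{equation}

Grassi and Mari\~no \cite{GM} conjectured that the bound states ($N$ even) and the resonances ($N$ odd) of \eqref{eq:diff} are the zeros of a finite sum over a Weyl orbit of $\mathfrak{su}(N)$. The sum is built from the Nekrasov--Shatashvili (NS) free energy, a series indexed by Young diagrams. Grassi, Gu and Mari\~no \cite[App.~A]{GGM} conjectured further that it is the Fredholm determinant. Using the connection matrix of \cite{BRT}, Baerman, Grassi and Ravazzini \cite[Theorem~1]{BGR} proved the quantization condition with the NS free energy replaced by monodromy data of \eqref{eq:ode}.

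Three matters remain open after \cite{BGR}. First, as its authors point out, the equality between these monodromy data and the Young-diagram series is conjectural. Second, their theorem concerns only the zeros of the sum, and the sum is defined only when the monodromy has distinct eigenvalues. Third, they predict a hierarchy of problems with $K=1,\dots,N-1$ quantization conditions, ending with the Toda chain, and they ask for a classification of the points where tunneling is suppressed.

We settle all three. Theorem~\ref{th:hier} gives the hierarchy, with multiplicities and for all $u$; its lowest level contains \cite[Theorem~1]{BGR}. Theorem~\ref{th:det} identifies the Fredholm determinant, and Theorem~\ref{th:NS} identifies the monodromy data with the instanton sums. The conjectures of \cite{GM,GGM} follow in Corollary~\ref{co:GM}, and the classification in Corollary~\ref{co:tun}.

Section~\ref{sec:main} states the results and Section~\ref{sec:tsst} compares them with earlier work. Section~\ref{sec:bases} constructs the solutions that we need. Sections~\ref{sec:hier}--\ref{sec:NS} prove the theorems, Section~\ref{sec:cor} proves the corollaries, and Section~\ref{sec:out} lists some open questions. Appendix~\ref{app:conv} fixes conventions and Appendix~\ref{app:est} proves two estimates.

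\section{Main Results}\label{sec:main}

All solutions of \eqref{eq:ode} are entire in $x$. The monodromy $X\phi(x)=\phi(x+2\pi\ri)$ has eigenvalues $\Sigma_j=\re^{2\pi\ri\sigma_j}$, where $\sum_j\sigma_j=0$. When these are distinct, let $\zeta_j=\re^{2\pi\ri\eta_j}$, with $\sum_j\eta_j=0$, be the ratio of the Floquet solutions normalized at $z=\re^x=0$ and at $z=\infty$; see \eqref{eq:zeta}. These are the data $\bs\sigma,\bs\eta$ of \cite{BGR}. We write $\sigma_{jk}=\sigma_j-\sigma_k$.

For $1\le p\le\lceil N/2\rceil$, let $\cB^\infty_p$ be the space of solutions that tend to zero as $\Re x\to+\infty$ along every horizontal line in the strip
\begin{equation}\label{eq:strip}
-\pi<\Im x<(N+1-2p)\pi\,.
\end{equation}
Define $\cB^0_p$ in the same way with $\Re x\to-\infty$. We will see that both spaces have dimension $p$. On the real axis, $p=\lceil N/2\rceil$ means square integrability at the given end, and $p=\lfloor N/2\rfloor$ means decay faster than any exponential. The three problems of \cite{BGR} therefore ask whether $\cB^0_m\cap\cB^\infty_{N-m}\neq0$, with
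\begin{equation}\label{eq:m}
m=\tfrac N2\quad(N\text{ even})\,,\qquad m=\tfrac{N+1}2\quad(N\text{ odd, Case 1})\,,\qquad m=\tfrac{N-1}2\quad(N\text{ odd, Case 2})\,.
\end{equation}
We call $u$ a \emph{Toda point} if $\cB^0_1=\cB^\infty_1$. By \cite{BRT}, these points form the joint spectrum of the closed Toda chain.

\begin{theorem}\label{th:hier}
There are entire functions $D^{(r)}_m(u)$, for $0\le m\le N$ and $r\in\BZ$, with the following properties.

\smallskip\noindent\textbf{Part I:} $D^{(r)}_0=D^{(r)}_N=1$. Whenever the $\Sigma_j$ are distinct and $0<m<N$,
\begin{equation}\label{eq:weyl}
D^{(r)}_m=\sum_{\bs n\in\mathcal W_N\cdot\bs\lambda_m}\frac{\exp\left(\ri\pi\left(2\bs\eta-\bs\rho+(2m-N+2r)\bs\sigma\right)\cdot\bs n\right)}{\prod_{\bs\alpha\in\Delta_+}\left(2\sin(\pi\bs\sigma\cdot\bs\alpha)\right)^{(\bs n\cdot\bs\alpha)^2}}\,.
\end{equation}

\noindent\textbf{Part II:} Let $1\le p,p'\le\lceil N/2\rceil$, $p+p'\le N$ and $1\le d\le\min(p,p')$. For every $u\in\BC^{N-1}$,
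\begin{equation}\label{eq:hier}
\dim\left(X^r\cB^0_p\cap\cB^\infty_{p'}\right)\ge d\quad\Longleftrightarrow\quad D^{(r)}_m(u)=0\ \text{ for all }\ p-d+1\le m\le N-p'+d-1\,.
\end{equation}
\end{theorem}

We abbreviate $D_m=D_m^{(0)}$. For $d=1$, \eqref{eq:hier} consists of $K=N+1-p-p'$ equations, one for each of $K$ consecutive fundamental weights. For $r=0$, the level $K=N-1$ is the Toda chain and the level $K=1$ gives the three conditions of \cite{BGR}. (In Case 2, replace $\bs n$ by $-\bs n$ to obtain their form of the sum.)

Next we introduce the operator. Fix $m$ as in \eqref{eq:m}, and a smooth real function $b$ with $b(\xi)=\pm1$ for $\pm\xi\ge1$. Let $H_u$ be the differential expression in \eqref{eq:ode} along the contour
\[
x=\gamma(\xi)=\xi+\tfrac{\ri\pi}{2}(2m-N)\,b(\xi)\,,\qquad \xi\in\BR\,.
\]
It acts in $L^2(\BR,\dd\xi)$ on the domain
\[
\mathcal D=\left\{f:\ \omega^{N-k}P^kf\in L^2\ \text{ for }0\le k\le N\right\},\qquad \omega=(\cosh\xi)^{1/N}\,.
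\]
For even $N$ the contour is the real axis. For odd $N$ it is an exterior complex scaling, which turns the resonances into eigenvalues.

\begin{theorem}\label{th:det}
The function $D_m$ is not identically zero, and $H_u:\mathcal D\to L^2$ is bijective if and only if $D_m(u)\ne0$. If $D_m(u^0)\neq0$, then for every $u\in\BC^{N-1}$ the operator $H_uH_{u^0}^{-1}-1$ is of trace class and
\begin{equation}\label{eq:det}
\det\left(H_uH_{u^0}^{-1}\right)=\frac{D_m(u)}{D_m(u^0)}\,.
\end{equation}
For even $N$ and real $u$, the operator $H_u$ is self-adjoint.
\end{theorem}

In particular, the order of a zero of $D_m$ in $E$ is the algebraic multiplicity of that eigenvalue or resonance.

Put $q=(-1)^N\Lambda^{2N}$ and $\bs a=-\ri\bs\sigma$. Appendix~\ref{app:conv} defines two power series in $q$ as limits of sums over Young diagrams. One is the free energy $\Finst(\bs a,q)$. The other is the polynomial $\tNS(y;\bs a,q)$, whose coefficients give the quantum Matone relations $u_k=u_k(\bs a,q)$.

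\begin{theorem}\label{th:NS}
Suppose that $\dist(\sigma_{jk},\BZ)\ge\delta>0$ for all $j\ne k$, and let $\mu=\min_{j\neq k}|\sigma_{jk}|$.

\smallskip\noindent\textbf{Part I:} The limits defining $\Finst$ and $\tNS$ exist at every order in $q$. There is a constant $c=c(N,\delta)>0$ such that both series converge for
\begin{equation}\label{eq:domain}
|\Lambda|^N<c\,(1+\mu)^{N-1}\,.
\end{equation}

\noindent\textbf{Part II:} In this domain, equation \eqref{eq:ode} with $t=\tNS$ has Floquet exponents $\sigma_j$, and
\begin{equation}\label{eq:etaNS}
\re^{2\pi\ri\eta_j}=\Lambda^{-2N\sigma_j}\prod_{k\ne j}\frac{\Gamma(1+\sigma_{jk})}{\Gamma(1-\sigma_{jk})}\,\exp\left(\ri\,\partial_{a_j}\Finst\right).
\end{equation}

\noindent\textbf{Part III:} Let $\Lambda>0$ be arbitrary. For every $u$ outside a proper analytic subset of $\BC^{N-1}$, the conclusions of Part II hold at $(u,\Lambda)$ after analytic continuation of $\tNS$ and $\partial_{\bs a}\Finst$ in $(\bs a,q)$.
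\end{theorem}

\begin{corollary}\label{co:GM}
Let $m$ be as in \eqref{eq:m}, let $D_m(u^0)\neq0$, and let $u$ and $\bs a$ be related by $t=\tNS$. Then
\begin{equation}\label{eq:GM}
\det\left(H_uH_{u^0}^{-1}\right)=\frac{\ri^{-m(N-m)}}{D_m(u^0)}\sum_{\bs n\in\mathcal W_N\cdot\bs\lambda_m}\frac{\exp\left(\left(\ri\,\partial_{\bs a}\FNS-\pi(2m-N)\bs a\right)\cdot\bs n\right)}{\prod_{\bs\alpha\in\Delta_+}\left(2\sinh(\pi\bs a\cdot\bs\alpha)\right)^{(\bs n\cdot\bs\alpha)^2}}\,.
\end{equation}
This holds with convergent series in the domain \eqref{eq:domain}, and after analytic continuation for every $\Lambda>0$ and generic $u$. At the remaining $u$, the determinant is the limit of the right-hand side.
\end{corollary}

Finally, let $n=\lfloor N/2\rfloor$ and $\nu(u)=\dim(\cB^0_n\cap\cB^\infty_n)$. This is the number of independent solutions that decay faster than any exponential at both ends of the real axis.

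\begin{corollary}\label{co:tun}
Let the potential $V_N$ be real.

\smallskip\noindent\textbf{Part I:} For even $N$, $\nu$ is the multiplicity of $E$ as an eigenvalue. For odd $N$, the resonances satisfy $\Im E\ge0$ in Case 1 and $\Im E\le0$ in Case 2, and $E$ is a real resonance if and only if $\nu\ge1$.

\smallskip\noindent\textbf{Part II:} For $1\le d\le n$, one has $\nu\ge d$ if and only if $D_m=0$ for all $m$ with $|m-N/2|<d$. Moreover $\nu\le n$, with equality exactly at the Toda points.

\smallskip\noindent\textbf{Part III:} For every $\Lambda>0$, each value $\nu=1,\dots,n$ occurs at some real $u$. Each of these values with $\nu<n$ occurs for uncountably many potentials.
\end{corollary}

Tunneling is said to be suppressed when there is a degenerate level ($N$ even) or a real resonance ($N$ odd). It has been expected that this happens precisely at the Toda points \cite{GM,FGP,GuM}. By Corollary~\ref{co:tun}, the expectation is correct for $N=3,4$ and fails for every $N\ge5$.

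\section{Relation to the TS/ST Correspondence and Earlier Work}\label{sec:tsst}

Formula \eqref{eq:GM} is the four-dimensional limit of the determinant formula of the topological string/spectral theory (TS/ST) correspondence \cite{GHM,CGM}. It was predicted in \cite{GGM} up to a normalization independent of $E$. By Theorem~\ref{th:det}, the normalization is independent of the potential as well. For even $N$, discreteness of the spectrum was proved in \cite{LST}. For $N=2$, the NS quantization condition was derived from isomonodromic tau functions and blowup equations in \cite{BGG}.

The solutions of the Baxter equation used below go back to \cite{Gutz,PG}. The nonlinear integral equation of \cite{NS} was derived from them in \cite{KT}, where a potential for $\log\zeta_j$ was found. The passage to \eqref{eq:ode} and its connection matrix is due to \cite{BRT}; see \cite{BBRT} for the Heun equation. Section~\ref{sec:bases} rederives what we need from these works, because we require coinciding $\Sigma_j$ and uniformity in $u$. Section~\ref{sec:WH} follows the construction of \cite{KT}.

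The link between Young diagrams and the Baxter or integral equation has been obtained in the physics literature by saddle points \cite{Pog,NPS} and by cluster expansions \cite{NS,MY,Bou}. Related results for opers were obtained with surface defects in \cite{JN}, and for the torus one-point block in \cite{DGP}. The existence of the limit of the free energy at each order also follows from \cite{NY}. Our proof starts from Nekrasov's $qq$-character identity \cite{Nek}. These derivations rely on expectation values factorizing in the limit, and we prove this by induction on the instanton number.

Two further tools are classical. The linear algebra in Section~\ref{sec:hier} is the block structure of the Pad\'e table \cite{Gragg}. Section~\ref{sec:det} uses the Gelfand--Yaglom method, for which see \cite{GLM}.

\section{Bases of Solutions and Connection Matrix}\label{sec:bases}

\subsection{The Baxter Equation}\label{sec:baxter}

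Put $g=\Lambda^N$ and $T(s)=\ri^Nt(-\ri s)=\prod_k(s-\tau_k)$, so that $\sum_k\tau_k=0$. For $I\subset\BZ$ define
\[
K_I(s)=\sum_J\prod_{n\in J}\frac{-q}{T(s+n)T(s+n+1)}\,,\qquad S_I(s)=\sum_{n\in I}\frac{|q|}{|T(s+n)T(s+n+1)|}\,,
\]
where $J$ runs over the finite subsets of $I$ with no two consecutive elements. Then $K_\emptyset=1$ and
\begin{equation}\label{eq:Kbound}
|K_I-K_{I'}|\le\re^{S_I}-\re^{S_{I'}}\qquad\text{for }I'\subset I\,.
\end{equation}
Write $K_\infty$, $K_0$ and $\cH$ for the cases $I=\{n\ge1\}$, $\{n\le-2\}$ and $\BZ$. Separating the terms that contain a given $n$ yields
\begin{align*}
K_\infty(s-1)&=K_\infty(s)-\frac{q\,K_\infty(s+1)}{T(s)T(s+1)}\,,\qquad K_0(s+1)=K_0(s)-\frac{q\,K_0(s-1)}{T(s)T(s-1)}\,,\\
\cH(s)&=K_\infty(s)K_0(s+1)-\frac{q\,K_\infty(s+1)K_0(s)}{T(s)T(s+1)}\,.
\end{align*}
By the first two relations, the functions
\begin{equation}\label{eq:Q}
Q_\infty(s)=\frac{g^sK_\infty(s)}{\prod_k\Gamma(1+s-\tau_k)}\,,\qquad Q_0(s)=\frac{g^{-s}K_0(s)}{\prod_k\Gamma(1-s+\tau_k)}
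\end{equation}
both solve
\begin{equation}\label{eq:baxter}
T(s)Q(s)=g\left(Q(s-1)+(-1)^NQ(s+1)\right).
\end{equation}
Up to a common exponential factor, they are the functions $Q^-$ and $Q^+$ of \cite{BGR}. Each is holomorphic in a half-plane, so \eqref{eq:baxter} shows that $g^{-s}Q_\infty$ and $g^sQ_0$ are entire in $(s,u,q)$. As $n\to+\infty$, the values $Q_\infty(s+n)$ and $Q_0(s-n)$ are eventually non-zero and are $O(C^n/n!^N)$, locally uniformly in $s$. In particular, neither function vanishes at two points $s$, $s+1$.

The third relation and the reflection formula give
\begin{equation}\label{eq:W}
W(s):=(-1)^Ng\left(Q_\infty(s)Q_0(s+1)-Q_\infty(s+1)Q_0(s)\right)=\cH(s)\prod_k\frac{\sin\pi(s-\tau_k)}{\pi}\,.
\end{equation}
Here $W$ is entire, while $\cH$ is periodic and tends to $1$ as $\Im s\to\pm\infty$. Hence $(2\pi\ri)^N\re^{\ri\pi Ns}W(s)=\Pi(\re^{2\pi\ri s})$, where $\Pi$ is a monic polynomial of degree $N$ with $\Pi(0)=(-1)^N$ and coefficients entire in $(u,q)$. Thus
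\begin{equation}\label{eq:Wsigma}
W(s)=\prod_j\frac{\sin\pi(s-\sigma_j)}{\pi}\,,\qquad \Pi(X)=\prod_j(X-\Sigma_j)\,,\qquad\sum_j\sigma_j=\sum_k\tau_k\,.
\end{equation}
By a common translation of $s$, $\tau_k$ and $\sigma_j$, these constructions extend to $\sum_k\tau_k\ne0$.

In each class of zeros of $W$ modulo $\BZ$, choose a point $\sigma$ with $Q_\infty(\sigma)\ne0$, and put $\zeta=Q_0/Q_\infty$ near $\sigma$. The difference $Q_0(s+n)-\zeta(s)Q_\infty(s+n)$ is divisible by $W(s)$ near $\sigma$ for $n=0,1$. By \eqref{eq:baxter} it is then divisible for all $n\in\BZ$, and it follows that $\zeta(\sigma)\neq0$. In the coordinate $X=\re^{2\pi\ri s}$, these germs define an invertible element
\[
\zeta\in\mathcal R:=\BC[X]/(\Pi)\,.
\]
If the $\Sigma_j$ are distinct, $\zeta$ is determined by its values $\zeta_j=\zeta(\Sigma_j)$, which satisfy
\begin{equation}\label{eq:zeta}
Q_0(\sigma_j+n)=\zeta_j\,Q_\infty(\sigma_j+n)\,,\qquad n\in\BZ\,.
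\end{equation}

\subsection{Canonical Solutions}

For $\bullet\in\{0,\infty\}$ define
\begin{equation}\label{eq:chi}
\chi_\bullet(x)=\sum_{s_0:\,W(s_0)=0}\ \Res_{s=s_0}\frac{Q_\bullet(s)\,\re^{sx}}{W(s)}\,.
\end{equation}
Since $Q_0\equiv\zeta Q_\infty$ modulo $W$, the terms decay factorially in both directions. The shift $X$ inserts $\re^{2\pi\ri s}$ in the residues, so that
\begin{equation}\label{eq:module}
\Pi(X)\chi_\bullet=0\,,\qquad\chi_0=\zeta(X)\chi_\infty\,.
\end{equation}
By \eqref{eq:baxter} and $W(s+1)=(-1)^NW(s)$, we have $T(\partial_x)\chi_\bullet=g\left((-1)^N\re^x+\re^{-x}\right)\chi_\bullet$. Therefore the functions
\[
\phi^\bullet_j(x)=\chi_\bullet(x+\ri\theta_j)\,,\qquad\theta_j=\pi\left(2j-1-\tfrac N2\right),\qquad j\in\BZ\,,
\]
solve \eqref{eq:ode}, and $X\phi^\bullet_j=\phi^\bullet_{j+1}$. The following statement is proved in Appendix~\ref{app:est}.

\begin{proposition}\label{pr:asy}
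The functions $\chi_\bullet$ are entire in $(x,u)$. Put $w=\re^{x/N}$ and $c_\Lambda=N^{-1/2}(2\pi/\Lambda)^{(N-1)/2}$. For $0\le k<N$,
\begin{align*}
\partial_x^k\chi_\infty&=(-1)^{N+1}c_\Lambda(-\Lambda w)^k\,w^{-\frac{N-1}2}\,\re^{-N\Lambda w}\left(1+O(w^{-1})\right), &&\Re x\to+\infty\,,\\
\partial_x^k\chi_0&=c_\Lambda(\Lambda/w)^k\,w^{\frac{N-1}2}\,\re^{-N\Lambda/w}\left(1+O(w)\right), &&\Re x\to-\infty\,,
\end{align*}
uniformly for $|\Im x|\le N\pi$ and locally uniformly in $u$.
\end{proposition}

The Wronskian of $N$ solutions is constant, because \eqref{eq:ode} has no term of order $N-1$. Shifting $x$ by $2\pi\ri$ shows that it takes the same value for any $N$ consecutive $\phi^\infty_j$, and likewise for the $\phi_j^0$. We evaluate it on the indices with $-N\pi<\theta_j\le N\pi$. Proposition~\ref{pr:asy} gives a Vandermonde determinant in the distinct numbers $\alpha_j=\re^{\ri\theta_j/N}$ at $+\infty$, and in the $\alpha_j^{-1}$ at $-\infty$. Including the prefactors $\alpha_j^{\mp(N-1)/2}$, the two values agree:
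\begin{equation}\label{eq:Wr}
\Wr(\phi^\infty_1,\dots,\phi^\infty_N)=\Wr(\phi^0_1,\dots,\phi^0_N)=\text{a non-zero constant independent of }u\,.
\end{equation}
So $f\mapsto f(X)\phi_1^\infty$ identifies $\mathcal R$ with the solution space, for every $u$, and $\Pi$ is the characteristic polynomial of the monodromy. Under this identification
\begin{equation}\label{eq:ident}
\phi^\infty_j=X^{j-1}\,,\qquad\phi^0_j=X^{j-1}\zeta\,.
\end{equation}
The connection matrix is therefore multiplication by $\zeta$. It has determinant $1$ by \eqref{eq:Wr}, which allows us to take $\sum_j\eta_j=0$.

\subsection{The Boundary Conditions}\label{sec:bc}

On a line $\Im x=h$, Proposition~\ref{pr:asy} applies to the basis of $\phi^\bullet_j$ with $-N\pi<\theta_j+h\le N\pi$. At its own end of the line, $\phi_j^\bullet$ decays super-exponentially if $|\theta_j+h|<N\pi/2$, and grows super-exponentially if $|\theta_j+h|>N\pi/2$. In the marginal case its modulus behaves like $\re^{-(N-1)|\Re x|/2N}$.

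The leading terms of a linear combination cannot cancel. At most two basis elements grow at the same rate, and two such elements oscillate with opposite non-zero frequencies in $\re^{|\Re x|/N}$. Their combination is therefore as large as its terms on a set of positive density.

It follows that $\phi^\bullet_1,\dots,\phi^\bullet_p$ decay throughout the strip \eqref{eq:strip}. Conversely, put $M=\lceil N/2\rceil$. Decay on a line just inside the lower edge confines a solution to the span of the indices $1,\dots,M$. Decay just inside the upper edge confines it to the indices $p-M+1,\dots,p$. Together these ranges contain $2M-p\le N$ consecutive indices, so the corresponding solutions are independent. Hence
\begin{equation}\label{eq:span}
\cB^\bullet_p=\operatorname{span}(\phi^\bullet_1,\dots,\phi^\bullet_p)\,.
\end{equation}
Taking $h=0$ gives the description on the real axis that was stated before \eqref{eq:m}.

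\section{Proof of Theorem~\ref{th:hier}}\label{sec:hier}

\subsection{The Corner Minors as Hankel Determinants}

Define $D^{(r)}_m$ as the bottom-left $m\times m$ minor of multiplication by $X^r\zeta$ in the basis $1,X,\dots,X^{N-1}$ of $\mathcal R$. Then $D_0^{(r)}=D^{(r)}_N=1$. By \eqref{eq:ident},
\begin{equation}\label{eq:DWr}
D^{(r)}_m=\frac{\Wr(\phi^\infty_1,\dots,\phi^\infty_{N-m},\phi^0_{r+1},\dots,\phi^0_{r+m})}{\Wr(\phi^\infty_1,\dots,\phi^\infty_N)}\,,
\end{equation}
which is entire in $u$.

For $f\in\mathcal R$, let $[f]$ be its coefficient of $X^{N-1}$. The functionals $f\mapsto[X^if]$ with $0\le i<m$ are related to the coefficients of $X^{N-1},\dots,X^{N-m}$ by a unitriangular matrix. Thus they all vanish exactly when $\deg f<N-m$, and
\begin{equation}\label{eq:hankel}
D^{(r)}_m=(-1)^{m(m-1)/2}\det\left([X^{r+i+j}\zeta]\right)_{0\le i,j<m}\,.
\end{equation}

If the $\Sigma_j$ are distinct, then $[f]=\sum_jf(\Sigma_j)/\Pi'(\Sigma_j)$. As in \cite{BGR}, the Cauchy--Binet formula gives
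\[
D^{(r)}_m=\sum_{|S|=m}\ \prod_{i\in S}\zeta_i\Sigma_i^r\prod_{i\in S,\,j\notin S}\frac1{\Sigma_i-\Sigma_j}\,.
\]
Put $\bs n=\sum_{i\in S}\bs e_i$ and write $\Sigma_i-\Sigma_j=2\ri\,\re^{\ri\pi(\sigma_i+\sigma_j)}\sin\pi\sigma_{ij}$. The exponentials contribute $\re^{\ri\pi(2m-N)\bs\sigma\cdot\bs n}$. The number of pairs $i\in S$, $j\notin S$ with $i>j$ is $m(N-m)/2-\bs\rho\cdot\bs n$. Rewriting the sines in terms of positive roots therefore produces the sign $\ri^{m(N-m)}\re^{-\ri\pi\bs\rho\cdot\bs n}$, whose first factor cancels the $m(N-m)$ factors of $\ri$ in the denominator. This proves Part I.

\subsection{Reduction to a Single Solution}\label{sec:reduce}

By \eqref{eq:ident} and \eqref{eq:span}, the intersection in \eqref{eq:hier} is isomorphic to the space of pairs of polynomials
\[
\mathcal P(p,p')=\left\{(A,B):\ \deg A<p\,,\ \ \deg B<p'\,,\ \ X^r\zeta A\equiv B\bmod\Pi\right\}.
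\]
Since $X^r\zeta$ is invertible, $A$ and $B$ vanish only together. For two non-zero pairs, $AB'-A'B$ is divisible by $\Pi$ and has degree at most $N-2$, so it is zero. Thus \emph{all non-zero pairs have the same ratio $B/A$}. In particular, $\deg A-\deg B$ is the same for all of them.

If $\dim\mathcal P(p,p')\ge d$, then $\deg A$ takes at least $d$ values, and a pair of lowest degree lies in $\mathcal P(p-d+1,p'-d+1)$. Conversely, multiplying a non-zero element of the latter space by $1,X,\dots,X^{d-1}$ gives $d$ independent elements of $\mathcal P(p,p')$. It therefore suffices to prove \eqref{eq:hier} for $d=1$.

\subsection{The \texorpdfstring{$K$}{K} Quantization Conditions}

Put $l=N-p'\ge p$ and $\langle f\rangle=[X^r\zeta f]$. Then $\mathcal P(p,p')\neq0$ if and only if some polynomial $A\ne0$ with $\deg A<p$ satisfies
\begin{equation}\label{eq:orth}
\langle X^iA\rangle=0\,,\qquad0\le i<l\,.
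\end{equation}
Such an $A$ is a null vector of the Hankel matrices \eqref{eq:hankel} for $p\le m\le l$, so their determinants vanish.

Conversely, assume $D_p^{(r)}=\dots=D^{(r)}_l=0$, and let $k<p$ be maximal with $D^{(r)}_k\neq0$. There is a monic $A$ of degree $k$ with $\langle X^iA\rangle=0$ for $i<k$. Suppose that \eqref{eq:orth} fails, and let $e$ be the first index at which it does, so that $k\le e<l$. Consider the bilinear form $\langle ff'\rangle$ on polynomials of degree at most $e$, in the basis
\[
1,X,\dots,X^{k-1},\quad A,XA,\dots,X^{e-k}A\,.
\]
Its matrix is block diagonal. The first block has determinant $\pm D^{(r)}_k$. The second is anti-triangular, with all antidiagonal entries equal to $\langle X^eA\rangle\ne0$. So $D^{(r)}_{e+1}\neq0$ with $k<e+1\le l$, a contradiction. This proves Part II. \qed

\section{Proof of Theorem~\ref{th:det}}\label{sec:det}

\subsection{Invertibility}\label{sec:inv}

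By Section~\ref{sec:bc}, there are no marginal solutions at the ends of $\gamma$. The decaying solutions form $\cB^0_m$ at the left end and $\cB^\infty_{N-m}$ at the right end. Hence $H_u$ has a kernel exactly when $D_m(u)=0$.

Introduce $\Psi=(\omega^{N-k-1/2}P^kf)_{0\le k<N}$ and the coordinate $\xi'=\int_0^\xi\omega$. The equation $H_uf=h$ becomes
\[
\frac{\dd\Psi}{\dd\xi'}=B(\xi')\Psi+\left(0,\dots,0,\ri\gamma'\omega^{-1/2}h\right)^T .
\]
As $\xi'\to\pm\infty$, the matrix $B$ tends to constant matrices with eigenvalues $\ri\kappa$, where $\kappa^N=-2g\,\re^{\ri\pi(2m-N)/2}$. None of these is purely imaginary. The system therefore has an exponential dichotomy on each half-line \cite[Lecture~4]{Coppel}.

If $D_m(u)\ne0$, the two decaying subspaces are complementary, and the dichotomy holds on the whole line. The Green's matrix is then bounded by $C\re^{-c|\xi'_1-\xi'_2|}$, so it defines a bounded operator on $L^2(\dd\xi')$. In the original variables, $\|\omega^{N-k}P^kf\|\le C\|h\|$ for $k<N$. The equation gives the same bound for $k=N$. Thus $H_u:\mathcal D\to L^2$ is bijective.

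Now let $V_N$ be real. If $N$ is even, $V_N(P)+2g\cosh x$ is symmetric on $\mathcal D$. For $E\notin\BR$ the operator $H_u$ therefore has no kernel, so $D_m\neq0$ and $H_u$ is bijective. This proves self-adjointness.

If $N$ is odd, let $\phi\in L^2(\BR)$ solve \eqref{eq:ode}. We use
\[
\overline\phi\,P^l\phi-\overline{P^l\phi}\,\phi=-\ri\partial_x\sum_{k<l}\overline{P^k\phi}\,P^{l-1-k}\phi\,.
\]
Only the marginal solutions contribute boundary terms, and for them $P^k\phi\sim(-\Lambda\re^{|x|/N})^k\phi$. Integration gives
\begin{equation}\label{eq:flux}
2\Im E\,\|\phi\|^2=J_--J_+\,,\qquad J_\pm=N\Lambda^{N-1}\lim_{x\to\pm\infty}\re^{(N-1)|x|/N}|\phi(x)|^2\,.
\end{equation}
Here $J_\pm$ vanishes exactly when the decay at $\pm\infty$ is super-exponential. In Case 1 we have $J_+=0$, so $D_m\ne0$ for $\Im E<0$. In Case 2 we have $J_-=0$, so $D_m\ne0$ for $\Im E>0$. Thus $D_m\not\equiv0$ in all cases.

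\subsection{The Trace Class Property}

We claim that $P^k:\mathcal D\to L^2$ is of trace class for $k\le N-2$. For $h=P^kf$, the norms of $\omega^2h$ and $\partial_\xi^2h$ are bounded by the norm of $f$ in $\mathcal D$. Equip $H^2(n,n+1)$ with the norm $(\omega(n)^4\|h\|^2+\|\partial_\xi^2h\|^2)^{1/2}$. Its inclusion in $L^2(n,n+1)$ has singular values $O\left((\omega(n)^2+j^2)^{-1}\right)$, $j\ge0$, and hence trace norm $O(1/\omega(n))$. These norms are summable over $n\in\BZ$, which proves the claim.

The difference $H_u-H_{u^0}$ is a combination of such $P^k$. So $\Xi(u)=\det(H_uH_{u^0}^{-1})$ is defined and entire. Let a dot denote the derivative with respect to one of the $u_k$. Where $D_m\neq0$, we have $\dot\Xi/\Xi=\Tr(\dot H_uH_u^{-1})$.

\subsection{Evaluation of the Trace}

Assume $D_m(u)\ne0$. Let $\Phi$ be the Wronskian matrix in the numerator of \eqref{eq:DWr}, with $r=0$, and write $\Phi'=\mathcal A\Phi$. Let $\mathsf p_\infty$ and $\mathsf p_0$ be the coordinate projections onto the columns $\phi^\infty_j$ and $\phi^0_j$. The matrix $\mathcal M=\Phi^{-1}\dot\Phi$ satisfies
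\[
\mathcal M'=\Phi^{-1}\dot{\mathcal A}\Phi\,,\qquad\tr\mathcal M=\dot D_m/D_m\,,
\]
where the second identity uses \eqref{eq:Wr}.

For $\mathsf f=(f,f',\dots,f^{(N-1)})^T$, the equation $H_uf=h$ reads $\mathsf f'=\mathcal A\mathsf f+\ri^Nh\,\mathsf e$, where $\mathsf e$ is the last basis vector. Define the row vector $\mathsf l$ by $\mathsf l\,\mathsf f=\dot H_uf$. Then $\dot{\mathcal A}=-\ri^N\mathsf e\,\mathsf l$ and $\mathsf l\,\mathsf e=0$. The kernel of $\dot H_uH_u^{-1}$ with respect to $\dd x'$ is
\[
\ri^N\,\mathsf l\,\Phi(x)\,\mathsf p_\infty\Phi(x')^{-1}\mathsf e\qquad\text{or}\qquad-\ri^N\,\mathsf l\,\Phi(x)\,\mathsf p_0\Phi(x')^{-1}\mathsf e\,,
\]
according as $x'$ precedes or follows $x$ on $\gamma$. It is continuous because $\mathsf l\,\mathsf e=0$, and its diagonal is $-\tr(\mathsf p_\infty\mathcal M')$.

On a compact interval, the trace of a trace class operator with continuous kernel is the integral of the diagonal \cite[Theorem~3.9]{Simon}. Exhausting the contour by such intervals, we obtain
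\begin{equation}\label{eq:trace}
\Tr(\dot H_uH_u^{-1})=\tr\mathcal M-\lim_{\xi\to-\infty}\tr(\mathsf p_0\mathcal M)-\lim_{\xi\to+\infty}\tr(\mathsf p_\infty\mathcal M)\,,
\end{equation}
provided that the two limits exist. We show that both are zero.

By Cramer's rule, $\det\Phi\cdot\tr(\mathsf p_\infty\mathcal M)$ is a sum of Wronskians in which one column $\phi^\infty_j$ has been replaced by $\dot\phi^\infty_j$. The leading term in Proposition~\ref{pr:asy} does not depend on $u$. By Cauchy's estimate, the new column is therefore smaller than the old one by a factor $O(\re^{-\xi/N})$.

Now expand the $\phi^0_i$ in the basis of $\phi^\infty_l$ whose asymptotics hold at the right end of $\gamma$. In a non-zero term, these $m$ columns are distinct and are chosen among the $m$ growing solutions and $\phi^\infty_j$. The product of the exponential factors is thus at most as large as for the full basis, where it equals $1$. The powers of $\re^{\xi/N}$ cancel as in \eqref{eq:Wr}. Hence $\tr(\mathsf p_\infty\mathcal M)=O(\re^{-\xi/N})$. The left end is treated in the same way.

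It follows that $\dot\Xi/\Xi=\dot D_m/D_m$ on the connected dense set $\{D_m\neq0\}$. Since $\Xi(u^0)=1$, this proves \eqref{eq:det}. \qed

\section{Proof of Theorem~\ref{th:NS}}\label{sec:NS}

We use homogeneity to multiply $\bs a$, $\epsilon_1$, $\epsilon_2$ and $y$ in Appendix~\ref{app:conv} by $\ri$. They become $\bs\sigma$, $-1$, $\epsilon$ and $s$. In these variables
\[
Z=\sum_{\bs Y}\Lambda^{2N|\bs Y|}\cZ_{\bs Y}\,,\qquad F:=\Finst=\lim_{\epsilon\to0}\epsilon\log Z\,,
\]
and $\ri^N\tNS(-\ri s)$ is the polynomial part of $\lim\langle\cY(s)\rangle$. We drop the constraint $\sum_j\sigma_j=0$, since everything is covariant under translations. Throughout, $\sigma_{jk}\notin\BZ$ for $j\neq k$, and $\vartheta(s)=\prod_j(s-\sigma_j)$.

We will show that the instanton sums and the Baxter function $Q_\infty$ solve the same functional equation. The following lemma yields both the existence of the limit and the uniqueness of the solution.

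\begin{lemma}\label{le:rat}
Let $G$ be a rational function vanishing at infinity. If $\vartheta(s)\left(G(s+1)-G(s)\right)$ has no poles, then $G=0$.
\end{lemma}

\begin{proof}
The difference $G(s+1)-G(s)$ has at most simple poles, at the $\sigma_j$. Its residues sum to zero along each coset of $\BZ$, and no coset contains two of the $\sigma_j$. So the difference has no poles, and it vanishes identically. A periodic rational function vanishing at infinity is zero.
\end{proof}

\subsection{The Dyson--Schwinger Identity}

Let $f$ be holomorphic near the set $\mathcal C=\bigcup_j(\sigma_j+\BZ)$. Insert the weight $\prod_b\re^{f(c_b)}$, a product over all boxes, into the sum over $\bs Y$. Denote the result by $Z[f]$ and the normalized average by $\langle\cdot\rangle_f$. For polynomial $f$ and generic $\epsilon$, every coefficient in $q$ of
\begin{equation}\label{eq:DS}
\langle\cY(s+\epsilon)\rangle_f+q\,\re^{f(s+1)}\left\langle\cY(s+1)^{-1}\right\rangle_f
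\end{equation}
is entire in $s$. This is the identity of \cite{Nek}. We recall its proof in order to fix the signs.

Put $\epsilon_+=\epsilon_1+\epsilon_2=\epsilon-1$. The function $\cY_{\bs Y}(s)$ has simple zeros at the contents of the addable boxes. It has simple poles at the contents of the removable boxes, shifted by $\epsilon_+$. Let $\bs Y'$ be obtained from $\bs Y$ by adding a box of content $c$. In the notation of \eqref{eq:char}, let $\mathcal S=\mathcal N-(1-\re^{\epsilon_1})(1-\re^{\epsilon_2})\mathcal K$. Then
\[
\mathcal T_{\bs Y'}-\mathcal T_{\bs Y}=\re^{-c}\mathcal S_{\bs Y}+\re^{c+\epsilon_+}\mathcal S_{\bs Y'}^*\,.
\]
Replace $c$ by $s$ in the two prefactors. The products of the weights of the two terms are then $(-1)^N\cY_{\bs Y}(s)$ and $\cY_{\bs Y'}(s+\epsilon_+)$. The weights $c-s$ and $s-c$, which cancel in the character at $s=c$, have ratio $-1$. Hence
\[
\cZ_{\bs Y'}\Res_{s=c}\cY_{\bs Y'}(s+\epsilon_+)=-(-1)^N\cZ_{\bs Y}\Res_{s=c}\cY_{\bs Y}(s)^{-1}\,.
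\]
After shifting $s$ by $1$, this says that the poles of \eqref{eq:DS} cancel in pairs.

\subsection{Existence of the Limit}

Write $\epsilon\log Z[f]=\sum_{k\ge1}q^kF_k[f]$. Each $F_k[f]$ is a finite sum of terms $R(\epsilon)\exp(f(c_1)+\dots+f(c_k))$, with $R$ rational and $c_i\in\mathcal C+\epsilon\BZ$. It therefore has a Laurent expansion
\[
F_k[f]=\sum_{n\ge-n_k}\epsilon^nF_{k,n}[f]\,,
\]
with $n_k$ independent of $f$. Each $F_{k,n}$ is an entire function of finitely many Taylor coefficients of $f$ at points of $\mathcal C$. For $s\notin\mathcal C$ define
\[
G_{k,n}(s)=\frac{\dd}{\dd\lambda}F_{k,n}\Big[f+\frac{\lambda}{s-\cdot}\Big]\Big|_{\lambda=0}\,.
\]
This is a rational function of $s$ that vanishes at infinity. Adding a constant $\lambda$ to $f$ multiplies $F_k$ by $\re^{k\lambda}$, so
\begin{equation}\label{eq:Ginf}
\lim_{s\to\infty}s\,G_{k,n}(s)=k\,F_{k,n}[f]\,.
\end{equation}

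By \eqref{eq:Yobs}, $\cY(s)=\vartheta(s)\prod_b\re^{\epsilon\ell_s(c_b)}$, where
\[
\ell_s(c)=\frac1\epsilon\log\frac{(s-c+1)(s-c-\epsilon)}{(s-c)(s-c+1-\epsilon)}=\frac1{s+1-c}-\frac1{s-c}+O(\epsilon)\,.
\]
Consequently
\begin{equation}\label{eq:Yexp}
\left\langle\cY(s)^{\pm1}\right\rangle_f=\vartheta(s)^{\pm1}\exp\sum_{k\ge1}q^k\,\frac{F_k[f\pm\epsilon\ell_s]-F_k[f]}{\epsilon}\,.
\end{equation}
If $F_{k,n'}$ vanishes identically for all $n'<n$, then the $k$th quotient in the exponent is
\begin{equation}\label{eq:lead}
\pm\epsilon^n\left(G_{k,n}(s+1)-G_{k,n}(s)\right)+O(\epsilon^{n+1})\,,
\end{equation}
locally uniformly for $s\notin\mathcal C$. The Laurent coefficients in $\epsilon$ of \eqref{eq:DS} are again entire in $s$, as one sees from Cauchy integrals over fixed small circles around the points of $\mathcal C$.

We prove by induction on $k$ that $F_{k,n}\equiv0$ for $n<0$. Assume this for all smaller $k$, and suppose that the least $n$ with $F_{k,n}\not\equiv0$ is negative. Let $f$ be a polynomial. By \eqref{eq:Yexp} and \eqref{eq:lead}, the coefficient of $q^k\epsilon^n$ in \eqref{eq:DS} is
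\[
\vartheta(s)\left(G_{k,n}(s+1)-G_{k,n}(s)\right),
\]
because all other contributions at order $q^k$ involve only $F_1,\dots,F_{k-1}$ and are regular at $\epsilon=0$. Lemma~\ref{le:rat} gives $G_{k,n}=0$, and \eqref{eq:Ginf} gives $F_{k,n}[f]=0$. Polynomials realize all finite jets, so $F_{k,n}\equiv0$, a contradiction.

Now take $f=0$ and put $G=\sum_kq^kG_{k,0}$. We have shown that the limit $F$ exists, and that $\langle\cY^{\pm1}\rangle\to\mathsf Y^{\pm1}$, where
\begin{equation}\label{eq:limit}
\mathsf Y(s)=\vartheta(s)\,\re^{G(s+1)-G(s)}\,,\qquad\mathsf Y(s)+\frac q{\mathsf Y(s+1)}\ \text{ is a polynomial in }s\text{ at each order}\,.
\end{equation}
This polynomial is the polynomial part of $\mathsf Y$, namely $\ri^N\tNS(-\ri s)$. By \eqref{eq:Ginf}, $sG(s)\to q\partial_qF$ as $s\to\infty$. Comparing the coefficients of $s^{N-2}$ gives Matone's relation
\begin{equation}\label{eq:matone}
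u_2=\sum_{j<k}a_ja_k+q\partial_qF\,.
\end{equation}

Finally, \eqref{eq:limit} has only one solution $G=O(q)$ whose coefficients are rational and vanish at infinity. Indeed, at the first order where two solutions differ, their difference satisfies the hypothesis of Lemma~\ref{le:rat}.

\subsection{Comparison with the Baxter Functions}\label{sec:WH}

Lemma~\ref{le:weak} in Appendix~\ref{app:est} provides roots $\tau_k(\bs\sigma,q)=\sigma_k+O(q)$, holomorphic in the domain \eqref{eq:domain}, for which the Floquet exponents are the $\sigma_j$. We use these roots from now on. Assume for the moment that $|\Re\sigma_j|<1/4$ and that $q$ is small. Define $w_\infty$ and $w_0$ by
\begin{equation}\label{eq:w}
Q_\infty(s)=\frac{g^s\,\re^{w_\infty(s)}}{\prod_j\Gamma(1+s-\sigma_j)}\,,\qquad Q_0(s)=\frac{g^{-s}\,\re^{w_0(s)}}{\prod_j\Gamma(1-s+\sigma_j)}\,.
\end{equation}
By \eqref{eq:Kbound}, Stirling's formula and $\sum_j\tau_j=\sum_j\sigma_j$, they are holomorphic and $O(|q|/(1+|s|))$ on $\Re s\ge-1/2$ and on $\Re s\le1/2$, respectively.

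Insert \eqref{eq:w} into the definition of $W$ and compare with \eqref{eq:Wsigma}. On the line $\mathsf C=\{\Re s=-1/2\}$, oriented upwards, this gives
\begin{equation}\label{eq:WH}
\cL(s):=w_\infty(s)+w_0(s+1)=\log\left(1+\Upsilon(s)\right),\qquad\Upsilon(s)=\frac{q\,\re^{\varphi(s)}}{\vartheta(s)\vartheta(s+1)}\,,
\end{equation}
where $\varphi(s)=w_\infty(s+1)+w_0(s)$. By Cauchy's formula,
\begin{equation}\label{eq:cauchy}
\frac1{2\pi\ri}\int_{\mathsf C}\frac{\cL(s')\,\dd s'}{s-s'}=\begin{cases}w_\infty(s)\,,&\Re s>-1/2\,,\\-w_0(s+1)\,,&\Re s<-1/2\,.\end{cases}
\end{equation}
The coefficient of $q^k$ in $\log(1+\Upsilon)$ involves only lower coefficients of $w_\infty$ and $w_0$. By induction it is rational, and \eqref{eq:cauchy} splits it into its polar parts on the two sides of $\mathsf C$. So all Taylor coefficients of $w_\infty$ and $w_0$ are rational functions vanishing at infinity.

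Put $\tilde G(s)=-w_\infty(s-1)$. Then
\[
\tilde{\mathsf Y}(s):=\vartheta(s)\,\re^{\tilde G(s+1)-\tilde G(s)}=\frac{g\,Q_\infty(s-1)}{Q_\infty(s)}\,,
\]
and \eqref{eq:baxter} says that $\tilde{\mathsf Y}(s)+q/\tilde{\mathsf Y}(s+1)=T(s)$. The uniqueness statement above gives $\tilde G=G$. Hence, as power series in $q$,
\begin{equation}\label{eq:identify}
\tNS=t\,,\qquad q\partial_qF=-\frac1{2\pi\ri}\int_{\mathsf C}\cL(s)\,\dd s\,.
\end{equation}

It remains to compute $\zeta_j$. Write $\partial_j=\partial/\partial\sigma_j$. Since $\cL$ is a function of $\Upsilon$,
\[
(q\partial_q\cL)\left(\frac1{s-\sigma_j}+\frac1{s+1-\sigma_j}+\partial_j\varphi\right)=(\partial_j\cL)\left(1+q\partial_q\varphi\right).
\]
By \eqref{eq:cauchy}, $\varphi$ is obtained by integrating $\cL$ along $\mathsf C$ against the symmetric kernel $\frac1{2\pi\ri}\left(\frac1{1+s-s'}+\frac1{1+s'-s}\right)$. The two terms containing $\varphi$ therefore have the same integral over $\mathsf C$. Integrating the other terms with \eqref{eq:cauchy} and \eqref{eq:identify}, we find
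\[
q\partial_q\left(w_0(\sigma_j)-w_\infty(\sigma_j)\right)=-q\partial_q\,\partial_jF\,.
\]
All these functions vanish at $q=0$, so $w_0(\sigma_j)-w_\infty(\sigma_j)=-\partial_jF=\ri\,\partial_{a_j}F$. Together with \eqref{eq:zeta} and \eqref{eq:w}, this is \eqref{eq:etaNS}.

\subsection{Convergence and Analytic Continuation}

The Taylor coefficients in $q$ of $\tNS$ and of $t$ are holomorphic on the connected set $\{\sigma_{jk}\notin\BZ\}$, and they agree on an open subset. So they agree everywhere. Since $t$ is holomorphic in the domain \eqref{eq:domain}, the series $\tNS$ converges there, and so does $F$ by \eqref{eq:matone}. This proves Part I.

At least one of $Q_\infty(\sigma_j)$ and $Q_\infty(\sigma_j+1)$ is non-zero. By \eqref{eq:zeta}, $\Lambda^{2N\sigma_j}\zeta_j$ is therefore a non-vanishing holomorphic function of $(u,q,\sigma_j)$ for $q\neq0$, as long as the $\Sigma_j$ are distinct. Identity \eqref{eq:etaNS} thus extends to the whole domain, which proves Part II.

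For Part III, let $\Omega$ be the set of $(u,q)$ at which $q$, the discriminant of $\Pi$, and the Jacobian of the map from $u$ to the coefficients of $\Pi$ are all non-zero. It is the complement of the zero set of an entire function. Taking $\mu$ large in Lemma~\ref{le:weak} shows that $\Omega$ meets every slice $q=\text{const}\ne0$, and that it contains points covered by Part II. Hence $\Omega$ is connected, and its complement in each such slice is a proper analytic subset.

On $\Omega$, the variables $(\bs\sigma,q)$ with $\sum_j\sigma_j=0$ are local coordinates. Along any path in $\Omega$, both $u$ and $\log(\Lambda^{2N\sigma_j}\zeta_j)$ continue analytically as functions of these coordinates, and the Gamma factors in \eqref{eq:etaNS} stay finite and non-zero. This continues $\tNS$ and $\partial_{\bs a}F$ to every point of $\Omega$ and preserves the identities. \qed

\section{Proof of the Corollaries}\label{sec:cor}

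By \eqref{eq:Ffull}, equation \eqref{eq:etaNS} says that $\re^{\ri\pi(2\bs\eta-\bs\rho)\cdot\bs n}=\re^{\ri\partial_{\bs a}\FNS\cdot\bs n}$ for all weights $\bs n$. Substituting this and $\bs\sigma=\ri\bs a$ into \eqref{eq:weyl} and \eqref{eq:det} gives \eqref{eq:GM}. The last assertion of Corollary~\ref{co:GM} holds because the determinant is entire in $u$.

We turn to Corollary~\ref{co:tun}. Part I follows from Section~\ref{sec:inv}, using \eqref{eq:flux} for odd $N$. The first statement of Part II is \eqref{eq:hier} with $p=p'=n$ and $r=0$. For $d=n$ the conditions are $D_1=\dots=D_{N-1}=0$. By \eqref{eq:hier} with $p=p'=1$, these characterize the Toda points.

For Part III, fix $1\le d\le n$, put $k=n-d$, and fix $\beta>0$. Let $R$ be large and $y^0_j=R(N+1-2j)/2$. We let $t$ have real roots $y_j$ in the convex set defined by $\sum_jy_j=0$ and $|y_j-y^0_j|\le1/8$. Lemma~\ref{le:weak}, with $\sigma_j^0=\ri y_j^0$ and $\delta=1/2$, gives
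\[
a_j=y_j+O(R^{-2})\,,\qquad K_\infty(\sigma_j)=1+O(R^{-2})\,.
\]
For real $u$ we have $\overline{\cH(-\bar s)}=\cH(s)$ and $\overline{Q_\infty(-\bar s)}=Q_0(s)$. Since $\sigma_j$ is the only zero of $W$ in its disc, $a_j$ is real and $\Sigma_j>0$. Moreover $\zeta_j=\re^{\ri\omega_j}$, with the continuous real phases
\[
\omega_j=-2Na_j\log\Lambda+2\sum_l\Im\log\Gamma\left(1+\ri(a_j-y_l)\right)-2\arg K_\infty(\sigma_j)\,.
\]
Stirling's formula gives $\omega_j(y)-\omega_j(y^0)=2N(y_j-y^0_j)\log R+O(1)$. For suitable integers $n_j$, we therefore have
\[
\omega_j(y)-2\pi n_j-2k\arg(\Sigma_j-\ri\beta)=2N(y_j-y_j^0)\log R+O(1)\,,
\]
with an error bounded independently of $R$. Project this vector onto the hyperplane of vectors with sum zero. For large $R$, Brouwer's theorem gives a point $y$ at which the projection vanishes, that is, at which the left-hand side is independent of $j$. At this point
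\[
(X+\ri\beta)^k\,\zeta\equiv C\,(X-\ri\beta)^k\bmod\Pi\,,\qquad C\neq0\,.
\]
These two polynomials are coprime. By Section~\ref{sec:reduce}, $\mathcal P(n,n)$ consists of the multiples of this pair by polynomials of degree less than $n-k=d$. So $\nu=d$.

If $k\ge1$, different $\beta$ give different ratios $B/A$, and hence different points $u$. A fixed potential has only countably many eigenvalues or resonances, so uncountably many potentials occur. \qed

\section{Outlook}\label{sec:out}

Several questions are not addressed here. We do not expect the domain \eqref{eq:domain} to be optimal: at large $\mu$, the semiclassical picture suggests convergence for $|\Lambda|<c\mu$. For odd $N$ we have defined resonances by the boundary conditions of \cite{BGR}, or equivalently by exterior complex scaling. We have not analyzed the globally dilated operator used in the numerical work of \cite{GM,FGP}.

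Equation \eqref{eq:w} and the identity $w_\infty(s)=-G(s+1)$ express the Baxter function through instanton sums. They should provide the analytic input that is assumed in the construction of eigenfunctions in \cite{FGP}. It would also be interesting to see whether the induction of Section~\ref{sec:NS} can be applied to the five-dimensional TS/ST correspondence.

\appendix

\section{Conventions for Roots and Instanton Sums}\label{app:conv}

The weights $\bs e_j$ of the fundamental representation of $\mathfrak{su}(N)$ satisfy $\bs e_j\cdot\bs e_k=\delta_{jk}-1/N$. We write $\bs\sigma=\sum_j\sigma_j\bs e_j$, and similarly for $\bs\eta$ and $\bs a$. The positive roots are $\Delta_+=\{\bs e_j-\bs e_k:j<k\}$, and $\bs\rho$ is half their sum. The Weyl orbit $\mathcal W_N\cdot\bs\lambda_m$ of the $m$th fundamental weight consists of the vectors $\sum_{j\in S}\bs e_j$ with $|S|=m$.

Let $\bs Y=(Y_1,\dots,Y_N)$ be a tuple of Young diagrams with $|\bs Y|$ boxes in total. The box $b=(i,j)$ of $Y_I$ has content $c_b=a_I+(i-1)\epsilon_1+(j-1)\epsilon_2$. Put $\mathcal N=\sum_I\re^{a_I}$ and $\mathcal K=\sum_b\re^{c_b}$, and let $*$ reverse the sign of all exponents. The tangent character of the instanton moduli space at $\bs Y$ is \cite{NY}
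\begin{equation}\label{eq:char}
\mathcal T_{\bs Y}=\mathcal N\mathcal K^*+\re^{\epsilon_1+\epsilon_2}\mathcal N^*\mathcal K-(1-\re^{\epsilon_1})(1-\re^{\epsilon_2})\mathcal K\mathcal K^*\,.
\end{equation}
It is a sum of $2N|\bs Y|$ exponentials. Their exponents, the weights, are the usual arm--leg factors, and $\cZ_{\bs Y}$ is the reciprocal of their product. With $q=(-1)^N\Lambda^{2N}$ and $\epsilon_1=\ri$, set
\[
Z=\sum_{\bs Y}q^{|\bs Y|}\cZ_{\bs Y}\,,\qquad\Finst=\ri\lim_{\epsilon_2\to0}\epsilon_2\log Z\,.
\]
Let $\langle\cdot\rangle$ be the average with weights $q^{|\bs Y|}\cZ_{\bs Y}/Z$, and let
\begin{equation}\label{eq:Yobs}
\cY_{\bs Y}(y)=\prod_I(y-a_I)\prod_b\frac{(y-c_b-\epsilon_1)(y-c_b-\epsilon_2)}{(y-c_b)(y-c_b-\epsilon_1-\epsilon_2)}\,.
\end{equation}
We define $\tNS(y)$ as the polynomial part, at $y=\infty$, of $\lim_{\epsilon_2\to0}\langle\cY(y)\rangle$. Its coefficients are the four-dimensional Wilson loops in the antisymmetric representations. All limits are taken order by order in $q$. As in \cite{FGP,BGR}, the full free energy is specified by
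\begin{equation}\label{eq:Ffull}
\ri\,\partial_{\bs a}\FNS=\ri\sum_j\left(\partial_{a_j}\Finst\right)\bs e_j-\sum_{\bs\alpha\in\Delta_+}\left(\frac{\ri\pi}2+2\ri(\bs\alpha\cdot\bs a)\log\Lambda+\log\frac{\Gamma(1-\ri\bs\alpha\cdot\bs a)}{\Gamma(1+\ri\bs\alpha\cdot\bs a)}\right)\bs\alpha\,.
\end{equation}

\section{Estimates for the Floquet Solutions}\label{app:est}

\begin{proof}[Proof of Proposition~\ref{pr:asy}]
The definitions give $\chi_0(x;\tau)=(-1)^{N+1}\chi_\infty(-x;-\tau)$, so it suffices to treat $\chi_\infty$. We first find its leading behavior for real $x\to+\infty$ and fixed $u$.

Choose $c\in\BR$ such that the lines $\Re s\in c+\BZ$ avoid all $\tau_k+\BZ$ and $\sigma_k+\BZ$. By \eqref{eq:Q} and \eqref{eq:W},
\[
\frac{Q_\infty(s)}{W(s)}=(-1)^Ng^s\,\frac{K_\infty(s)}{\cH(s)}\prod_k\Gamma(\tau_k-s)\,.
\]
On these lines $K_\infty/\cH$ is bounded, and by \eqref{eq:Kbound} it tends uniformly to $1$ as $\Re s\to-\infty$. In the same limit $\prod_k\Gamma(\tau_k-s)/\Gamma(-s)^N\to1$ uniformly, because $\sum_k\tau_k=0$. The integral of $Q_\infty\re^{sx}/W$ along one of the lines converges, and it tends to zero factorially as the line moves to the right.

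Put $R_0=\Lambda\re^{x/N}$, and take the line $\Re s=-R$ with $|R-R_0|\le1$. The residues to its left can be expressed through $Q_0$, and their sum is $O(\re^{-Rx/2})$. The residues to its right add up to
\[
\frac{(-1)^{N+1}}{2\pi}\int_\BR\Gamma(R+\ri v)^NR_0^{-N(R+\ri v)}\left(1+o(1)\right)\dd v\,.
\]
Substitute $v=\sqrt R\,v'$. The ratio $R_0^{-\ri v}\,\Gamma(R+\ri v)/\Gamma(R)$ tends to $\re^{-v'^2/2}$. Its squared modulus is
\[
\prod_{n\ge0}\left(1+\frac{v^2}{(R+n)^2}\right)^{-1}\le\frac1{1+v'^2}\,.
\]
Dominated convergence applies since $N\ge2$, and Stirling's formula gives
\begin{equation}\label{eq:realasy}
\chi_\infty(x)\sim(-1)^{N+1}N^{-1/2}(2\pi/R_0)^{(N-1)/2}\,\re^{-NR_0}\,.
\end{equation}

Next, write the equation for $\chi_\infty$ as a first-order system for $(w^{-k}\partial_x^k\chi)_{k<N}$ in the variable $w$. It has an irregular singularity of rank one at $w=\infty$. Its leading matrix is independent of $u$ and has distinct eigenvalues. The formal solutions are $w^{-(N-1)/2}\re^{-N\Lambda\alpha w}(1+O(w^{-1}))$ with $\alpha^N=1$.

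We use the classical existence theorem for such systems \cite[Theorem~12.3]{Wasow}, in its version with parameters \cite{HS}. It states that every open sector of angle $\pi$ carries a fundamental system with these asymptotics, holomorphic in $u$ near any given point, and with errors uniform in $u$ and on closed subsectors.

In the sector $|\arg w|<\pi/2$, equation \eqref{eq:realasy} and the absence of cancellations (Section~\ref{sec:bc}) identify $\chi_\infty$ with $(-1)^{N+1}c_\Lambda$ times the solution with $\alpha=1$. This proves holomorphy in $u$. On each ray with $|\arg w|<\pi/N$, this solution is strictly smaller than all the others, so it is determined there by its asymptotics. It therefore coincides with the $\alpha=1$ solution of the sectors $\varepsilon<\pm\arg w<\pi+\varepsilon$, for small $\varepsilon>0$. The three sectors cover $|\arg w|\le\pi$.
\end{proof}

\begin{lemma}\label{le:weak}
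Let $\dist(\sigma^0_{jk},\BZ)\ge\delta$ for $j\neq k$, where $0<\delta\le1/2$. Put $\mu=\min_{j\ne k}|\sigma^0_{jk}|$ and $\varkappa=|q|(1+\mu)^{2-2N}$. Suppose that $\varkappa$ is smaller than a suitable constant depending only on $N$ and $\delta$. Then, for $\max_j|\tau_j-\sigma^0_j|\le\delta/4$, the Floquet exponents can be chosen holomorphic in $(\tau,q)$, with
\[
\sigma_j=\tau_j+O(\varkappa)\,,\qquad K_\infty(\sigma_j)=1+O(\varkappa)\,.
\]
Moreover, the map $\tau\mapsto\bs\sigma$ has an inverse near $\bs\sigma^0$ that is holomorphic in $(\bs\sigma,q)$ for all such $q$.
\end{lemma}

\begin{proof}
All constants depend only on $N$ and $\delta$. On the circle $|s-\sigma^0_j|=\delta/2$ we have
\[
|s+n-\tau_k|\ge C^{-1}\left(1+|n+\sigma^0_{jk}|\right)\qquad\text{for all }n\in\BZ\text{ and all }k\,.
\]
For fixed $n$, at most one of the numbers $|n+\sigma^0_{jk}|$ is less than $\mu/2$. Hence $S_\BZ\le|q|\sum_n|T(s+n)|^{-2}\le C\varkappa$, and $\cH=1+O(\varkappa)$ on the circle by \eqref{eq:Kbound}. The same bounds hold inside the circle for $n\ge1$, which gives the estimate for $K_\infty$.

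By \eqref{eq:W} and the argument principle, $W$ has exactly one zero $\sigma_j$ inside the circle, and
\[
\sigma_j-\tau_j=-\frac1{2\pi\ri}\oint\log\cH(s)\,\dd s=O(\varkappa)\,.
\]
These zeros are distinct modulo $\BZ$, so they are all the Floquet exponents. The integer $\sum_j(\sigma_j-\tau_j)$ is small and therefore zero. By Cauchy's estimates, $\bs\sigma-\tau$ has derivative $O(\varkappa)$ on the polydisc of radius $\delta/8$ about $\bs\sigma^0$. The contraction principle then gives the inverse on the polydisc of radius $\delta/16$.
\end{proof}

\end{document}
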